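# Spin waves for the quantum Heisenberg ferromagnet in random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the spin-wave formula for the low-temperature free energy of the quantum Heisenberg ferromagnet on $\mathbb Z^d$, in every dimension and in random environment. The spins and couplings may form any ergodic and uniformly elliptic field, or the bonds may be diluted at any supercritical density. The stiffness of the magnons is the homogenized diffusion matrix of a single random walk. For $d=2$ and no disorder, this supplies the bound left open by Napiórkowski and Seiringer. We also obtain Bloch's law in a weak field and the asymptotics of the zero-field spin correlations at the thermal length. The proof views the Hamiltonian as the generator of a partial exclusion process and transfers one-particle homogenization to its partition function.

## 1 Introduction

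According to spin-wave theory [3, 13], a ferromagnet at low temperature behaves as an ideal Bose gas of magnons. Its free energy should then be proportional to $T^{1+d/2}$, with a constant determined by the motion of one magnon. The difficulty in proving this is that magnons interact through a hard core and a nearest-neighbour attraction, both of order one.

In alloys and diluted magnets, the spins and couplings vary from site to site. The same law is expected to hold, with a stiffness equal to the conductivity of a random resistor network divided by the spin density [16]. Magnons are now no longer plane waves, so the disorder has to be homogenized inside a many-body problem.

The Hamiltonian is equivalent to minus the generator of a partial exclusion process, whose maximal occupancies are twice the spins. Floreani, Redig and Sau [14] derived the hydrodynamics of this process in random environment. They used self-duality and a ladder representation to carry the homogenization of one walk over to the particle system. We apply this transference idea to the partition function, which involves the spectrum for all particle numbers at once.

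### 1.1 Model

An *environment* consists of integers $\alpha_x\ge1$, $x\in\mathbb Z^d$, and couplings $J_{xy}=J_{yx}\ge0$ which vanish unless $|x-y|=1$. Its law and expectation are denoted by $\mathcal P$ and $\mathbb E$.

**Assumption 1.1 (Elliptic or diluted environment).** There is $\mathfrak c\in\mathbb N$ such that $\alpha_x\le\mathfrak c$ and one of the following holds.

- **(E)** $d\ge1$, the law $\mathcal P$ is stationary and ergodic under translations, and $J_{xy}\in[\mathfrak c^{-1},\mathfrak c]$ on every edge.
- **(P)** $d\ge2$, the $\alpha_x$ equal a deterministic constant, the couplings are i.i.d. in $\{0\}\cup[\mathfrak c^{-1},\mathfrak c]$, and $\mathcal P(J_{xy}>0)$ exceeds the bond percolation threshold.

Let $\mathcal C$ be the infinite cluster of edges with positive coupling, so that $\mathcal C=\mathbb Z^d$ under (E). Each $x\in\mathcal C$ carries a quantum spin $\mathbf S_x$ of size $\alpha_x/2$. For finite $\Lambda\subset\mathbb Z^d$, set
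$$
H_\Lambda=2\sum_{\{x,y\}\subseteq\Lambda\cap\mathcal C}J_{xy}\Big(\frac{\alpha_x\alpha_y}{4}-\mathbf S_x\cdot\mathbf S_y\Big),\qquad
\mathcal N=\sum_{x\in\Lambda\cap\mathcal C}\Big(\frac{\alpha_x}2-S^3_x\Big).
$$
The operator $\mathcal N$ counts the magnons. For $\beta>0$ and $\mu\ge0$, let
$$Z_\Lambda=\operatorname{Tr}e^{-\beta H_\Lambda-\mu\mathcal N},$$
and let $\langle\cdot\rangle$ be the corresponding Gibbs state. The magnetic field is $\mu/\beta$. With $\Lambda_m=\{0,\dots,m-1\}^d$, the pressure
$$
\psi(\beta,\mu)=\lim_{m\to\infty}m^{-d}\log Z_{\Lambda_m}
$$
exists almost surely and is deterministic (Appendix B). The free energy is $f=-\psi/\beta$.

A single magnon moves as the random walk $X$ on $\mathcal C$ with generator
$$
Ag(x)=\sum_yJ_{xy}\alpha_y\,(g(y)-g(x)).
$$
For $J\equiv1$ this is the dual walk of [14]. We write $P_x$ for its law, $p_t$ for its transition probabilities, and $q_t(x,y)=p_t(x,y)/\alpha_y$ for its symmetric heat kernel. The walk is diffusive, with a deterministic non-degenerate covariance matrix which we denote by $2\mathsf D$. Without disorder, $\mathsf D=J\alpha\,\mathrm{Id}$. In general, $\mathsf D$ is the effective conductivity of the network with conductances $J_{xy}\alpha_x\alpha_y$, divided by $\mathbb E[\alpha_0\mathbf 1_{0\in\mathcal C}]$ (see [11]).

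### 1.2 Low-temperature asymptotics and discussion of related literature

Our main result, Theorem 2.1, identifies the limit of $\beta^{d/2}\psi(\beta,\mu)$. Besides bounded jump rates and ergodicity, its proof needs two facts about the walk:

1. the asymptotics of the averaged return probability;
2. two-sided bounds on the heat kernel near the diagonal, outside rare regions.

For the model without disorder, Conlon and Solovej [6] and Tóth [23] obtained upper bounds on the free energy of the right order. Correggi, Giuliani and Seiringer [7] proved the spin-wave formula for $d=3$. Napiórkowski and Seiringer [19] proved it for $d=1$. For $d=2$ they proved the upper bound on $f$ and left the lower bound open. Theorem 2.1 provides this bound. As far as we know, it is also the first proof of the formula for a disordered ferromagnet in any dimension.

We take from [7] the localization in cubes, the use of a rough bound and of the $SU(2)$ symmetry to limit the number of magnons, and the use of projected free bosons as trial states. In [7] the attraction is controlled through a pointwise estimate on the two-particle density of eigenfunctions. We instead bound the Hamiltonian from below by a long-range one, whose couplings are the heat kernel of the dual walk. This weakens the attraction without changing the stiffness, and it works on every graph.

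That bound rests on the octopus inequality of Caputo, Liggett and Richthammer [4], applied through the doubling argument of Alon and Kozma [2]. Related comparisons between one and many particles appear in recent work on mixing times [1, 5, 17].

Section 2 contains the results and the plan of the proof. Section 3 treats the one-particle problem and Section 4 the many-body problem. The comparison inequalities and the existence of the pressure are proved in the appendices.

## 2 Main results and strategy of the proof

Set
$$
c_*=(4\pi)^{-d/2}(\det\mathsf D)^{-1/2},\qquad \operatorname{Li}_\nu(z)=\sum_{k\ge1}z^kk^{-\nu}.
$$

**Theorem 2.1 (Spin-wave free energy in quenched random environment).** *Under Assumption 1.1, for every $\mu\ge0$,*
$$
\lim_{\beta\to\infty}\beta^{d/2}\psi(\beta,\mu)=c_*\operatorname{Li}_{1+d/2}(e^{-\mu}).
$$
*In particular, in zero field, $f\sim-c_*\zeta(1+d/2)\,\beta^{-1-d/2}$.*

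For the square lattice with spin $S$ and $J=1/2$, the normalization of [7, 19], this reads $f\sim-\pi/(24S\beta^2)$.

In the next two statements, $\Lambda=\Lambda_m$. We write $Y_{m,\beta}\rightsquigarrow y$ if there is a deterministic function $\delta(\beta)$, vanishing as $\beta\to\infty$, such that $\limsup_m|Y_{m,\beta}-y|\le\delta(\beta)$ almost surely for each $\beta$.

**Corollary 2.2 (Energy and Bloch's law).** *Under Assumption 1.1,*
$$
\frac{\beta^{1+d/2}}{m^d}\langle H_\Lambda\rangle\rightsquigarrow\frac d2\,c_*\operatorname{Li}_{1+d/2}(e^{-\mu})\quad(\mu\ge0),\qquad
\frac{\beta^{d/2}}{m^d}\langle\mathcal N\rangle\rightsquigarrow c_*\operatorname{Li}_{d/2}(e^{-\mu})\quad(\mu>0).
$$

**Theorem 2.3 (Correlations at the thermal length).** *Under Assumption 1.1, for every $\sigma>0$ and $\mu\ge0$,*
$$
\frac{\beta^{d/2}}{m^d}\sum_{\substack{x,y\in\Lambda\cap\mathcal C\\x\ne y}}q_{\sigma\beta}(x,y)\Big\langle\frac{\alpha_x\alpha_y}4-\mathbf S_x\cdot\mathbf S_y\Big\rangle\ \rightsquigarrow\ \gamma(\sigma):=c_*\sum_{k\ge1}e^{-k\mu}\big(k^{-d/2}-(k+\sigma)^{-d/2}\big).
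$$

**Remark 2.4 (Zero field).** Let $\mu=0$ and $\sigma\to\infty$. Then $\gamma(\sigma)$ tends to Bloch's constant $c_*\zeta(d/2)$ if $d\ge3$, and grows like $c_*\log\sigma$ if $d=2$. Since $\sigma$ is fixed before $\beta\to\infty$, we make no claim about spontaneous magnetization at fixed temperature.

**Remark 2.5 (Weak bonds).** Diffusivity of the walk alone does not imply Theorem 2.1. Take $d\ge2$, $\alpha\equiv1$, and i.i.d. couplings in $(0,1]$ with $\mathcal P(J_{xy}\le u)=u^a$, where $0<a<1/4$. The walk is diffusive [18]. Allow magnons only on the even sites whose $2d$ couplings are all at most $1/\beta$. This gives
$$\psi\ge\tfrac12\beta^{-2da}\log(1+e^{-2d-\mu})\gg\beta^{-d/2}.$$

### 2.1 Ladder and duality

For a finite set $V$, let $\mathfrak F(V)\cong(\mathbb C^2)^{\otimes V}$ be the space of functions of the subsets of $V$. Let $\mathfrak F_n$ be its $n$-particle sector and $\mathcal N$ the particle number. The operator $\mathsf T_{ab}$ exchanges $a$ and $b$, with $\mathsf T_{aa}=1$. For a real symmetric kernel $w$ on $V$, define
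$$
\mathcal H[w]=\sum_{\{a,b\}\subseteq V}w(a,b)(1-\mathsf T_{ab}),\qquad
\Delta_wg(a)=\sum_{b\in V}w(a,b)(g(a)-g(b)).
$$
Each $1-\mathsf T_{ab}$ is non-negative, and $\mathcal H[w]$ acts on $\mathfrak F_1$ as $\Delta_w$.

As in [14, Appendix A], we replace each site by a ladder:
$$
V_\Lambda=\{(x,i):x\in\Lambda\cap\mathcal C,\ 1\le i\le\alpha_x\}.
$$
Functions and kernels on $\mathcal C$ are lifted to the ladder by ignoring the rung $i$. The spin space is the subspace $\mathfrak S_\Lambda\subseteq\mathfrak F(V_\Lambda)$ fixed by all permutations of the rungs within each site. On this subspace, for $x\neq y$,
$$
\sum_{i,j}\big(1-\mathsf T_{(x,i)(y,j)}\big)=2\Big(\frac{\alpha_x\alpha_y}4-\mathbf S_x\cdot\mathbf S_y\Big).
$$
Hence $H_\Lambda$ is the restriction of $\mathcal H[J]$ to $\mathfrak S_\Lambda$.

Every $\mathcal H[w]$ commutes with the operators that add or remove a particle, summed over its position. This $SU(2)$ symmetry is the algebraic form of self-duality [21, 15]. It yields the decomposition by total spin $|V|/2-r$,
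$$
\mathfrak F(V)\cong\bigoplus_{0\le r\le|V|/2}\mathfrak W_r\otimes\mathbb C^{|V|-2r+1},\qquad\mathfrak W_r\subseteq\mathfrak F_r,\tag{2.1}
$$
where $\mathfrak W_r$ is the kernel of the removal operator in $\mathfrak F_r$. We call the $r$-th summand *level $r$*. There, $\mathcal H[w]$ acts on the first factor only, $\mathcal N\ge r$, and the Casimir identity gives
$$
\sum_{\{a,b\}\subseteq V}(1-\mathsf T_{ab})=r(|V|-r+1)\ge r|V|/2.\tag{2.2}
$$

### 2.2 Strategy of the proof

The transfer from one magnon to many uses two comparisons, both proved in Appendix A.

**Proposition 2.6 (Spreading the couplings).** *Let $V$ be finite and let $w\ge0$ be symmetric.*

*(a) For every $t>0$, $\ \mathcal H[e^{-t\Delta_w}]\le t\,\mathcal H[w]$.*

*(b) In every state on $\mathfrak F(V)$, the function $\mathsf d(a,b)=\langle1-\mathsf T_{ab}\rangle^{1/2}$ satisfies the triangle inequality.*

Let $q^\Lambda_t$ be the heat kernel of the walk with jumps out of $\Lambda$ suppressed. Between rungs of different sites, $e^{-t\Delta_J}$ equals $q_t^\Lambda$. Between rungs of the same site, $1-\mathsf T_{ab}$ vanishes on $\mathfrak S_\Lambda$. Therefore
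$$
H_\Lambda\ge t^{-1}\mathcal H[q_t^\Lambda]\qquad\text{on }\mathfrak S_\Lambda.\tag{2.3}
$$
The jump rates are bounded. So, for fixed $t$, replacing $q^{\Lambda_m}_t$ by $q_t$ in any part of this sum changes it by $o(m^d)$ in norm.

For the second comparison, let $\mathfrak B_n$ be the space of symmetric functions on $V^n$. Let $\Delta_w^{(n)}$ be the sum of $\Delta_w$ over the $n$ coordinates. Let $\mathsf P$ multiply by the indicator that all coordinates are distinct, and identify $\mathfrak F_n$ with $\mathsf P\mathfrak B_n$.

**Lemma 2.7 (Exclusion and free bosons).** *Let $\Psi\in\mathfrak B_n$.*

*(a) If $w\ge0$, then $(\mathsf P\Psi,\mathcal H[w]\mathsf P\Psi)\le(\Psi,\Delta_w^{(n)}\Psi)$.*

*(b) If $\Psi=\mathsf P\Psi$, then $(\Psi,\mathcal H[w]\Psi)\ge(\Psi,\Delta_w^{(n)}\Psi)-n^2\max|w|\,\|\Psi\|^2$ for every real symmetric $w$.*

For $w=J$ the error in (b) is too large to be useful. We first apply (2.3) with $t$ slightly smaller than $\beta$. This replaces a one-particle energy $\lambda$ by $(1-e^{-t\lambda})/t$, which hardly affects energies of order $1/\beta$. It also reduces the couplings to size $t^{-1-d/2}$.

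We then cut space into cubes slightly larger than $\sqrt\beta$. By (2.1), only polylogarithmically many magnons matter in each cube, and the error in (b) becomes negligible. The opposite bound follows from (a).

## 3 Homogenization for a single magnon

Constants $c,C$ may depend on $d$, $\mathcal P$, $\mu$ and $\sigma$, but not on $\beta$ or on the realization of the environment. Define the non-increasing function
$$
\theta(t)=\mathbb E[\mathbf 1_{0\in\mathcal C}\,p_t(0,0)].
$$
Given $c_0>0$, a translate $B$ of $\Lambda_\ell$ is a *good block* if $|B\cap\mathcal C|\ge c_0\ell^d$ and
$$
c_0\ell^{-d}\le q_{\ell^2}(x,y)\le c_0^{-1}\ell^{-d}\qquad\text{for all }x\in B\cap\mathcal C,\ y\in\mathcal C,\ |x-y|_\infty\le2\ell.
$$

### 3.1 Return probability and good blocks

**Proposition 3.1 (One-particle input).** *Under Assumption 1.1, $t^{d/2}\theta(t)\to c_*$ as $t\to\infty$. Moreover, for some $c_0>0$,*
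$$\mathcal P(\Lambda_\ell\text{ is not good})\le C\ell^{-d-1}.$$

*Proof.* Assume (E). After adding loops and rescaling time by a constant, $X$ is a constant-speed walk with uniformly elliptic weights. The parabolic Harnack inequality of [10] gives, for $t\ge1$ and some $\eta>0$,
$$
q_t(x,y)\le Ct^{-d/2},\qquad |q_t(x,y)-q_t(x,x)|\le Ct^{-d/2}\big(|x-y|/\sqrt t\big)^\eta,
$$
and also $q_t(x,y)\ge ct^{-d/2}$ for $|x-y|_\infty\le2\sqrt t$. Thus all blocks are good when $c_0$ is small.

The walk with conductances $J_{xy}\alpha_x\alpha_y$ satisfies a quenched invariance principle [22]. So does its time change $X$, by the argument of [14, Section 3.1], which uses only ergodicity and ellipticity. Now
$$P_0(|X_t|\le\delta\sqrt t)=\sum_{|y|\le\delta\sqrt t}\alpha_yq_t(0,y).$$
Let $t\to\infty$ and then $\delta\to0$. The ergodic theorem and the Hölder bound give $t^{d/2}q_t(0,0)\to c_*/\mathbb E[\alpha_0]$ almost surely. Bounded convergence yields the limit of $t^{d/2}\theta(t)$.

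Assume (P). We use [8, Theorem 1] after a linear change of time. It provides $\eta>0$ and random times $\mathcal T_x$, with $\mathcal P(\mathcal T_x\ge u)\le Ce^{-cu^\eta}$, such that for $x,y\in\mathcal C$ and $t\ge\max(\mathcal T_x,C|x-y|)$,
$$
\big|p_t(x,y)-\mathcal P(0\in\mathcal C)^{-1}g_t(x-y)\big|\le Ct^{-d/2-1/4}.
$$
Here $g_t$ is the centred Gaussian density with covariance $2t\mathsf D$. This gives the limit of $t^{d/2}\theta(t)$ and, by a union bound over $x\in\Lambda_\ell$, the required kernel bounds. Finally, for large $\ell$,
$$\mathcal P\big(|\Lambda_\ell\cap\mathcal C|\le\tfrac12\mathcal P(0\in\mathcal C)\ell^d\big)\le e^{-c\ell^{d-1}},$$
by [12] for $d=2$ and [20] for $d\ge3$. ∎

### 3.2 Heat traces in a cube

From now on $\beta$ is large, and
$$
\ell=\Big\lfloor\frac{\sqrt\beta}{\log\beta}\Big\rfloor,\quad t=\ell^2,\quad M=\lceil(\log\beta)^{2d+4}\rceil,\quad L=M\ell,\quad k_0=\lceil\log\beta\rceil.
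$$
Thus $\log^2\beta\le\beta/t\le2\log^2\beta$. A *cube* $Q$ is a translate of $\Lambda_L$. It is *good* if its $M^d$ blocks are good. Proposition 3.1 and the choice of scales give
$$
\mathcal P(Q\text{ is not good})=o(\beta^{-d/2}),\qquad\log\beta=o(L^d\beta^{-d/2}).\tag{3.1}
$$
Since $q_u(x,y)^2\le q_u(x,x)q_u(y,y)$ and $q_u(x,x)$ is non-increasing in $u$, a good cube satisfies
$$
q_u(x,y)\le c_0^{-1}\ell^{-d}\qquad\text{for all }x,y\in Q\cap\mathcal C,\ u\ge t.\tag{3.2}
$$

Two one-particle operators are attached to $Q$.

- $\Delta$ is the operator $\Delta_w$ on $\ell^2(V_Q)$ with $w=q_t/t$.
- $h$ is $-A$ with zero boundary values outside $Q^\circ$, acting on $\ell^2(Q^\circ\cap\mathcal C,\alpha)$. Here $Q^\circ$ is the set of sites whose lattice neighbours all lie in $Q$.

Let $\tau$ be the first time at which $X$ is outside $Q^\circ$.

**Lemma 3.2 (Exit from a cube).** *For every $u\ge1$,*
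$$\sum_{x\in Q\cap\mathcal C}\alpha_xP_x(\tau\le u)\le CL^{d-1}\sqrt u.$$

*Proof.* The sum is at most $CL^{d-1}+(1,(1-e^{-uh})1)$, with the scalar product of $\ell^2(Q^\circ\cap\mathcal C,\alpha)$. Let
$$\chi(x)=\min\{1,\operatorname{dist}(x,\mathbb Z^d\setminus Q^\circ)/\sqrt u\}.$$
Since $0\le1-e^{-uh}\le\min(1,uh)$, the scalar product is at most $2\|1-\chi\|^2+2u(\chi,h\chi)$. Only $CL^{d-1}\sqrt u$ sites and edges contribute to this expression, each by at most $C$. ∎

**Lemma 3.3 (Heat traces).** *The following hold for large $\beta$.*

*(a) If $Q$ is good and $u\ge\min(1,\sigma)\beta$, all entries of $e^{-u\Delta}$ are at most $C\ell^{-d}$.*

*(b) Uniformly in $1\le k\le k_0$,*
$$
\mathbb E\big[\mathbf 1_{Q\text{ good}}\operatorname{tr}e^{-k\beta\Delta}\big]\le(1+o(1))\,c_*L^d(k\beta)^{-d/2}.
$$

*(c) If $Q$ is good and $u\ge2t$, then*
$$\operatorname{tr}e^{-uh}\ge\sum_{x\in Q\cap\mathcal C}p_u(x,x)-C\ell^{-d}L^{d-1}\sqrt u.$$

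*Proof.* (a) The chain generated by $-\Delta$ jumps from $a$ to $b$ at rate $q_t(a,b)/t$, where $b=a$ is allowed. Its total rate $\varrho$ at $a$ is at least $c_0^2/t$. Decompose at the first jump. By (3.2), and because the columns of $e^{-v\Delta}$ sum to one,
$$
e^{-u\Delta}(a,b)\le e^{-u\varrho}+\int_0^ue^{-v\varrho}\,\frac{c_0^{-1}\ell^{-d}}{t}\,dv\le e^{-c\log^2\beta}+c_0^{-3}\ell^{-d}.
$$

(b) The lifted kernel $q_t$ is symmetric and stochastic on the infinite ladder, and its $n$-th power is $q_{nt}$ for $n\ge1$. Set $\Delta_\infty=(1-q_t)/t$. Its compression to $\ell^2(V_Q)$ is $\Delta+R/t$, where $R$ multiplies by $R(a)=\sum_{b\notin V_Q}q_t(a,b)$. Lemma 3.2 gives $\operatorname{tr}R\le CL^{d-1}\ell$.

Let $u=k\beta$. The function $v\mapsto\operatorname{tr}e^{-u(\Delta+vR/t)}$ is convex, and killing decreases transition probabilities. Together with (a), this gives, on a good cube,
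$$
\operatorname{tr}e^{-u\Delta}\le\operatorname{tr}e^{-u(\Delta+R/t)}+\frac ut\operatorname{tr}(Re^{-u\Delta})
\le\sum_{a\in V_Q}e^{-u\Delta_\infty}(a,a)+CL^du^{-d/2}\,\frac{(u/t)^{1+d/2}}M.
$$
The last fraction tends to zero, since $u/t\le C\log^3\beta$.

Let $\xi$ be a Poisson variable of mean $u/t\ge\log^2\beta$, and let $\eta=(\log\beta)^{-1/4}$. Expand $e^{-u\Delta_\infty}$ in powers of $q_t$. The expectation of the sum over $a$ is then at most
$$
L^d\Big[\theta((1-\eta)u)+\mathfrak c\operatorname{Prob}\big(\xi<(1-\eta)u/t\big)\Big].
$$
The probability is at most $e^{-\frac12(\log\beta)^{3/2}}$, and Proposition 3.1 concludes.

(c) By time reversal,
$$P_x(X_u=x,\tau\le u)\le2P_x(X_u=x,\tau\le u/2).$$
We have $X_\tau\in Q$, and $u-\tau\ge t$ on the last event. The strong Markov property and (3.2) therefore bound the right-hand side by $C\ell^{-d}\alpha_xP_x(\tau\le u)$. Sum over $x$ and apply Lemma 3.2. ∎

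## 4 Proof of the spin-wave asymptotics

To treat both theorems together, we include a perturbation. Fix $\sigma>0$ and $|\varepsilon|\le1/(2\sigma)$. Only $\varepsilon=0$ is needed for Theorem 2.1.

On $\mathfrak F(V_Q)$ define
$$
\mathbf H_Q=\mathcal H[q_t/t],\qquad W_Q=\mathbf 1_{Q\text{ good}}\,\mathcal H[e^{-\sigma\beta\Delta}],\qquad
Z_Q^+(\varepsilon)=\operatorname{Tr}e^{-\beta\mathbf H_Q-\varepsilon W_Q-\mu\mathcal N}.
$$
These operators commute with the permutations of rungs. Proposition 2.6(a) gives $0\le W_Q\le\sigma\beta\mathbf H_Q$. Hence
$$
\beta\mathbf H_Q+\varepsilon W_Q\ge\tfrac12\beta\mathbf H_Q,\qquad0\le\log Z_Q^+(\varepsilon)\le CL^d.\tag{4.1}
$$

Let $H_Q^\circ$ be the compression of $H_Q$ to the spin states with no magnon outside $Q^\circ$. Set $Z_Q^-=\operatorname{Tr}e^{-\beta H_Q^\circ-\mu\mathcal N}$, so that $Z_Q^-\ge1$. Finally, let
$$\overline W=L^{-d}\sum_{Q\subseteq\Lambda_m}W_Q,$$
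where the sum runs over all cubes contained in $\Lambda_m$.

**Lemma 4.1 (Decoupling).** *We have $\psi\ge L^{-d}\,\mathbb E\log Z_Q^-$. Moreover, almost surely,*
$$
\limsup_{m\to\infty}\big(-\varepsilon m^{-d}\langle\overline W\rangle\big)\le L^{-d}\,\mathbb E\log Z_Q^+(\varepsilon)-\psi.\tag{4.2}
$$

*Proof.* Fix one of the $L^d$ periodic tilings by cubes, and keep the cubes inside $\Lambda=\Lambda_m$. They cover all but $o(m^d)$ sites.

Compress $H_\Lambda$ to the states with no magnon outside the sets $Q^\circ$. Edges not contained in a retained cube then contribute nothing. The min-max principle gives $Z_\Lambda\ge\prod_QZ_Q^-$.

For the other direction, apply (2.3) and discard all pairs not contained in a retained cube. Replace $q^\Lambda_t$ by $q_t$, and enlarge the trace from $\mathfrak S_\Lambda$ to $\mathfrak F(V_\Lambda)$. Together with the Peierls–Bogoliubov inequality, this gives
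$$
\log Z_\Lambda-\varepsilon\sum_Q\langle W_Q\rangle\le\log\operatorname{Tr}_{\mathfrak S_\Lambda}e^{-\beta H_\Lambda-\mu\mathcal N-\varepsilon\sum_QW_Q}\le\sum_Q\log Z_Q^+(\varepsilon)+o(m^d).
$$
Average both bounds over the tilings and apply the ergodic theorem. ∎

### 4.1 Upper bound on the pressure

Let $0=\lambda_0\le\lambda_1\le\cdots$ be the eigenvalues of $\Delta$, and put
$$
F_\mu(u)=-\log(1-e^{-\mu-u}),\qquad\phi_\varepsilon(u)=u+\varepsilon(1-e^{-\sigma u})\ge u/2.
$$

**Proposition 4.2 (Reduction to free magnons).** *For large $\beta$, every good cube satisfies $\beta\lambda_1\ge M^{-d-1}$ and*
$$
\log Z_Q^+(\varepsilon)\le C\log\beta+\sum_{j\ge1}F_\mu(\phi_\varepsilon(\beta\lambda_j)).
$$

*Proof.* Write $V=V_Q$ and $\mathbf H=\mathbf H_Q$. Each block satisfies $c_0\ell^d\le|V_B|\le\mathfrak c\ell^d$.

*Step 1: a rough bound.* Keep only the pairs inside each block, and lower their couplings to $c_0\ell^{-d}/t$. By (2.2), the resulting block Hamiltonian is at least $cr/t$ on level $r$ of that block. Since $\dim\mathfrak W_r\le|V_B|^r$ and $\beta/t\ge\log^2\beta$,
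$$
\operatorname{Tr}e^{-\beta\mathbf H/4}\le\prod_B(|V_B|+1)\sum_{r\ge0}\big(|V_B|e^{-c\beta/t}\big)^r\le e^{CM^d\log\beta}.\tag{4.3}
$$

*Step 2: energy of a level.* For blocks $B,B'$, let $\mathcal K_{B,B'}$ be the average of $1-\mathsf T_{ab}$ over $a\in V_B$ and $b\in V_{B'}$. By Proposition 2.6(b) and the Cauchy–Schwarz inequality,
$$
1-\mathsf T_{a_0a_k}\le k\sum_{i=1}^k(1-\mathsf T_{a_{i-1}a_i}).
$$
Join distinct blocks $B,B'$ by a self-avoiding path $B_0,\dots,B_k$ of adjacent blocks, with $k\le dM$. Average the last inequality over $a_i\in V_{B_i}$. Since $q_t\ge c_0\ell^{-d}$ between adjacent blocks, we obtain
$$\mathcal K_{B,B'}\le CMt\ell^{-d}\,\mathbf H.$$
The same bound is immediate for $B=B'$. Summing over all pairs of blocks gives
$$\sum_{\{a,b\}\subseteq V}(1-\mathsf T_{ab})\le CM^{2d+1}\ell^dt\,\mathbf H.$$
By (2.2) and $|V|\ge c_0M^d\ell^d$,
$$
\mathbf H\ge\frac{c\,r}{M^{d+1}t}\qquad\text{on level }r\text{ of }\mathfrak F(V).\tag{4.4}
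$$
The space $\mathfrak W_1$ consists of the mean-zero functions on $V$, so the case $r=1$ gives the bound on $\lambda_1$.

*Step 3: high levels.* Set $n_0=M^{2d+1}$. By (4.1), (4.3) and (4.4), the levels $r>n_0$ contribute to $Z^+_Q(\varepsilon)$ at most
$$
e^{-cM^d\log^2\beta}\operatorname{Tr}e^{-\beta\mathbf H/4}\le1.
$$

*Step 4: low levels.* We have $\beta\mathbf H+\varepsilon W_Q=\mathcal H[w']$ with
$$w'=\beta q_t/t+\varepsilon e^{-\sigma\beta\Delta},\qquad\Delta_{w'}=\phi_\varepsilon(\beta\Delta).$$
By (3.2) and Lemma 3.3(a),
$$n_0^2\max|w'|\le Cn_0^2\ell^{-d}\log^2\beta\le1.$$
By (2.1), Lemma 2.7(b) and the min-max principle, the levels $r\le n_0$ contribute at most
$$
(|V|+1)\sum_{r\le n_0}e^{-\mu r}\operatorname{Tr}_{\mathfrak F_r}e^{-\mathcal H[w']}\le e\,(|V|+1)\sum_{r\le n_0}e^{-\mu r}\operatorname{Tr}_{\mathfrak B_r}e^{-\Delta_{w'}^{(r)}}.
$$
Evaluate the last sum in the occupation basis. The zero mode holds at most $n_0$ particles, and we remove the constraint on the other modes. The sum is therefore at most
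$$(n_0+1)\exp\sum_{j\ge1}F_\mu(\phi_\varepsilon(\beta\lambda_j)).$$
Taking logarithms finishes the proof. ∎

Define a measure $\mathsf N_\beta$ on $(0,\infty)$ by
$$
\int g\,d\mathsf N_\beta=\beta^{d/2}L^{-d}\,\mathbb E\Big[\mathbf 1_{Q\text{ good}}\sum_{j\ge1}g(\beta\lambda_j)\Big].
$$
Proposition 4.2, (3.1) and (4.1) give
$$
\beta^{d/2}L^{-d}\,\mathbb E\log Z_Q^+(\varepsilon)\le\int F_\mu\circ\phi_\varepsilon\,d\mathsf N_\beta+o(1).\tag{4.5}
$$
Expand $F_\mu(u)=\sum_{k\ge1}k^{-1}e^{-k\mu-ku}$. By Lemma 3.3(b), uniformly in $k\le k_0$,
$$
\int e^{-ku}\,d\mathsf N_\beta\le(1+o(1))c_*k^{-d/2}.\tag{4.6}
$$
The measure $\mathsf N_\beta$ is supported on $u\ge M^{-d-1}$. Writing $k=k_0+i$ for the remaining terms, we get
$$
\sum_{k>k_0}\frac1k\int e^{-ku}\,d\mathsf N_\beta\le F_0(M^{-d-1})\int e^{-k_0u}\,d\mathsf N_\beta\le C\,\frac{\log\log\beta}{(\log\beta)^{d/2}}\longrightarrow0.\tag{4.7}
$$
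With (4.2) at $\varepsilon=0$, we conclude that
$$
\beta^{d/2}\psi(\beta,\mu)\le\int F_\mu\,d\mathsf N_\beta+o(1)\le c_*\operatorname{Li}_{1+d/2}(e^{-\mu})+o(1).\tag{4.8}
$$

### 4.2 Lower bound on the pressure

*Proof of Theorem 2.1.* It remains to bound $\psi$ from below. We may assume $\mu>0$, because $\psi$ is non-increasing in $\mu$ and the claimed limit is continuous at $\mu=0$.

Let $Q$ be good, and let $(\nu_j,\varphi_j)$ be orthonormal eigenpairs of $h$. Extend the $\varphi_j$ by zero and lift them to $V_Q$. The lift is an isometry which carries the quadratic form of $h$ to that of $\Delta_J$. Let $\mathcal K$ be the span of the $\varphi_j$ with $\nu_j\le1/t$. By (3.2),
$$
\sum_{\nu_j\le1/t}\varphi_j(x)^2\le e\,q_t(x,x)\le\kappa:=e\,c_0^{-1}\ell^{-d}.
$$
Thus $\dim\mathcal K\le CM^d$, and $\|g\|_\infty^2\le\kappa\|g\|^2$ for all $g\in\mathcal K$.

Let $\Psi$ belong to the symmetric tensor power $\operatorname{Sym}^n\mathcal K$. Applying the last bound in the second coordinate gives
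$$\sum_{a,\mathbf b}|\Psi(a,a,\mathbf b)|^2\le\kappa\|\Psi\|^2.$$
A union bound over pairs of coordinates then yields $\|\mathsf P\Psi\|^2\ge(1-n^2\kappa)\|\Psi\|^2$. Moreover, $\mathsf P\Psi$ is invariant under the permutations of rungs and has no magnon outside $Q^\circ$. It is therefore a trial state for $H_Q^\circ$.

Set $n_1=M^{d+1}$ and $\beta'=\beta/(1-n_1^2\kappa)=(1+o(1))\beta$. Lemma 2.7(a) and the min-max principle imply
$$
Z_Q^-\ge\sum_{n\le n_1}e^{-\mu n}\operatorname{Tr}_{\operatorname{Sym}^n\mathcal K}e^{-\beta'h^{(n)}},
$$
where $h^{(n)}$ is the sum of $h$ over the coordinates. Without the restriction $n\le n_1$, the right-hand side is the partition function of an ideal Bose gas. Its mean particle number is at most $\dim\mathcal K/(e^\mu-1)\le n_1/2$. By Markov's inequality, the restriction loses at most a factor $2$. Hence, for any fixed $k_1$,
$$
\log Z_Q^-\ge-\log2+\sum_{\nu_j\le1/t}F_\mu(\beta'\nu_j)\ge-\log2+\sum_{k\le k_1}\frac{e^{-k\mu}}k\Big(\operatorname{tr}e^{-k\beta'h}-L^de^{-\beta/t}\Big).
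$$

Apply Lemma 3.3(c). Its error term is $o(L^d\beta^{-d/2})$, since $(\sqrt\beta/\ell)^{d+1}/M\to0$. Take expectations, using (3.1) and the bound $\log Z_Q^-\ge0$ on cubes that are not good. Lemma 4.1 gives
$$
\psi(\beta,\mu)\ge\sum_{k\le k_1}\frac{e^{-k\mu}}k\,\theta(k\beta')-o(\beta^{-d/2}).
$$
Apply Proposition 3.1 and then let $k_1\to\infty$. ∎

*Proof of Corollary 2.2.* The function $\log Z_\Lambda$ is convex in $\beta$ and in $\mu$, with derivatives $-\langle H_\Lambda\rangle$ and $-\langle\mathcal N\rangle$. Bound these derivatives by the difference quotients at $(1\pm\eta)\beta$ and at $\mu\pm\eta$, respectively. Let $m\to\infty$, then $\beta\to\infty$, and finally $\eta\to0$. ∎

### 4.3 Correlations

*Proof of Theorem 2.3.* We first compute the limit of $\langle\overline W\rangle$ and then compare it with the sum in the theorem.

*Step 1: the limit of $\langle\overline W\rangle$.* By Theorem 2.1, the inequalities (4.8) are asymptotic equalities. In view of (4.7), this forces asymptotic equality in (4.6) for every fixed $k$. That is,
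$$\int e^{-ku}\,d\mathsf N_\beta\to\int e^{-ku}\,d\mathsf N,\qquad\text{where }\ \mathsf N(du)=\frac{c_*u^{d/2-1}}{\Gamma(d/2)}\,du.$$
The function $e^u\big(F_\mu(\phi_\varepsilon(u))-F_\mu(u)\big)$ extends continuously to $[0,\infty]$, also when $\mu=0$. It is therefore a uniform limit of polynomials in $e^{-u}$. From (4.2) and (4.5) we obtain, almost surely,
$$
\limsup_{m\to\infty}\big(-\varepsilon\beta^{d/2}m^{-d}\langle\overline W\rangle\big)\le\int(F_\mu\circ\phi_\varepsilon-F_\mu)\,d\mathsf N+o(1),
$$
with a deterministic error. By dominated convergence, the derivative of the integral at $\varepsilon=0$ is
$$
-\int\frac{1-e^{-\sigma u}}{e^{\mu+u}-1}\,\mathsf N(du)=-\gamma(\sigma).
$$
Taking small $\varepsilon$ of both signs gives $\beta^{d/2}m^{-d}\langle\overline W\rangle\rightsquigarrow\gamma(\sigma)$.

*Step 2: removing the random time.* Let $\mathsf d$ be the function of Proposition 2.6(b) in the Gibbs state, and set
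$$
G(u)=\tfrac12\sum_{a,b\in V_\Lambda}q_u^\Lambda(a,b)\,\mathsf d(a,b)^2.
$$
The sum in the theorem equals $G(\sigma\beta)+o(m^d)$. By (2.3) and Corollary 2.2, for large $m$,
$$
G(u)\le u\langle H_\Lambda\rangle\le Cu\,\beta^{-1-d/2}m^d.\tag{4.9}
$$
The triangle inequality for $\mathsf d$, the semigroup property and Minkowski's inequality give
$$\big|G(u)^{1/2}-G(u')^{1/2}\big|\le G(|u-u'|)^{1/2}.$$
Let $\xi$ be Poisson with mean $\sigma\beta/t$. The last two displays show that the mean of $|G(t\xi)-G(\sigma\beta)|$ is at most $C(t/\beta)^{1/4}\beta^{-d/2}m^d$.

Define
$$
\mathsf e(a)=\sum_{b\in V_\Lambda}e^{-\sigma\beta\Delta_\infty}(a,b)\,\mathsf d(a,b)^2.
$$
The mean of $G(t\xi)$ equals $\frac12\sum_a\mathsf e(a)+o(m^d)$. It thus suffices to compare $\sum_a\mathsf e(a)$ with $2\langle\overline W\rangle$.

*Step 3: removing the cubes.* We use Davies' method [9]. Conjugating $A$ by $e^{\lambda|\cdot-x|}$, with $0\le\lambda\le1$, raises its quadratic form by at most $C\lambda^2$. Hence $p_t(x,y)\le Ce^{C\lambda^2t-\lambda|x-y|}$. Choose $\lambda=c\log\beta/\ell$ with $c$ small. Then a step with law $q_t$ is longer than $\ell\log\beta$ with probability at most $e^{-c'\log^2\beta}$.

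For $U$ a subset of the ladder, consider the chain which proposes such steps at rate $1/t$ and rejects those leaving $U$. With probability at least $1-\beta^{-d}$, it makes at most $\log^3\beta$ proposals before time $\sigma\beta$, all within distance $\mathsf r=\ell\log^4\beta$ of its starting point.

Let $V'$ and $V''$ be the parts of $V_Q$ within distance $\mathsf r$ and $2\mathsf r$ of the complement of $Q$. With the above probability, the chain for $U=V_Q$ can be coupled to agree with:

- the unrestricted chain, if it starts outside $V'$;
- the chain for $U=V''$, if it starts in $V'$.

Apply Proposition 2.6(a) on $V''$ and use $\mathsf d^2\le2$. For a good cube $Q\subseteq\Lambda$ this gives
$$
\Big|2\langle W_Q\rangle-\sum_{a\in V_Q}\mathsf e(a)\Big|\le\sum_{a\in V'}\mathsf e(a)+\frac{\sigma\beta}t\sum_{a,b\in V''}q_t(a,b)\,\mathsf d(a,b)^2+C\beta^{-d}L^d.
$$
For the other cubes, the left-hand side is at most $CL^d$.

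A given rung lies in $V''$ for at most a fraction $C\mathsf r/L$ of the cubes that contain it. Sum over $Q$ and use (4.9) and the ergodic theorem. Almost surely,
$$
\limsup_{m\to\infty}m^{-d}\Big|2\langle\overline W\rangle-\sum_a\mathsf e(a)\Big|\le C\Big(\frac{\mathsf r}L\,\beta^{-d/2}+\beta^{-d}+\mathcal P(Q\text{ is not good})\Big).
$$
Since $\mathsf r/L=\log^4\beta/M\to0$, the right-hand side is $o(\beta^{-d/2})$ by (3.1). ∎

## Appendix A Comparison inequalities

The octopus inequality [4, Theorem 2.3] states the following. For $c\in V$ and weights $w_a\ge0$, $a\ne c$,
$$
\sum_{\{a,b\}\subseteq V\setminus\{c\}}w_aw_b\,(1-\mathsf T_{ab})\le\Big(\sum_{a\ne c}w_a\Big)\sum_{a\ne c}w_a(1-\mathsf T_{ac}).\tag{A.1}
$$
It holds in the regular representation of the symmetric group. It therefore holds in every unitary representation, and in particular on $\mathfrak F(V)$.

*Proof of Proposition 2.6.* (a) We use the doubling argument of [2], keeping track of the holding probabilities so that no constant is lost. Let $K$ be a symmetric stochastic matrix. For $a\ne b$,
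$$
K^2(a,b)=\sum_{c\notin\{a,b\}}K(a,c)K(b,c)+\big(K(a,a)+K(b,b)\big)K(a,b).
$$
Apply (A.1) at each $c$ with $w_a=K(a,c)$. These weights sum to $1-K(c,c)$. In the resulting upper bound for $\mathcal H[K^2]$, the coefficient of $K(a,b)(1-\mathsf T_{ab})$ is
$$
(1-K(a,a))+(1-K(b,b))+K(a,a)+K(b,b)=2.
$$
Thus $\mathcal H[K^2]\le2\mathcal H[K]$. Iterating,
$$\mathcal H[e^{-t\Delta_w}]\le2^n\mathcal H[e^{-2^{-n}t\Delta_w}],$$
and the right-hand side converges to $t\mathcal H[w]$ as $n\to\infty$.

(b) For distinct $a,b,c$, apply (A.1) with only two non-zero weights, $w_a=u$ and $w_b=1$. This gives
$$
\mathsf d(a,b)^2\le(1+u)\,\mathsf d(a,c)^2+(1+u^{-1})\,\mathsf d(c,b)^2.
$$
Optimize over $u>0$. ∎

*Proof of Lemma 2.7.* By symmetry of $\Psi$,
$$
(\Psi,\Delta_w^{(n)}\Psi)=n\sum_{\mathbf a\in V^{n-1}}\sum_{\{b,c\}\subseteq V}w(b,c)\,|\Psi(\mathbf a,b)-\Psi(\mathbf a,c)|^2.
$$
The form $(\mathsf P\Psi,\mathcal H[w]\mathsf P\Psi)$ is the same sum, restricted to the terms in which both $(\mathbf a,b)$ and $(\mathbf a,c)$ have distinct coordinates. This proves (a).

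If $\Psi=\mathsf P\Psi$, the omitted terms have the form $w(b,c)|\Psi(\mathbf a,b)|^2$, with $c$ one of the $n-1$ entries of $\mathbf a$. Their total contribution is at most $n(n-1)\max|w|\,\|\Psi\|^2$ in absolute value. This proves (b). ∎

## Appendix B Existence of the pressure

Removing one edge from the Hamiltonian changes $\log Z_\Lambda$ by at most $C\beta$. Tile $\Lambda_m$ by translates of $\Lambda_R$, average over the $R^d$ shifts of the tiling, and apply the ergodic theorem. Almost surely, every limit point of $m^{-d}\log Z_{\Lambda_m}$ then lies within $C\beta/R$ of $R^{-d}\,\mathbb E\log Z_{\Lambda_R}$. Letting $R\to\infty$ shows that the limit exists and is deterministic.

The functions $m^{-d}\log Z_{\Lambda_m}$ are uniformly Lipschitz in $(\beta,\mu)$. Hence one set of environments of full measure serves for all values of the parameters.
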